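\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\Rad{{\mathcal R}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{co}{Corollary}

\begin{document}

\title[Sharp inequalities for the Radon transform]{Sharp inequalities for the Radon transform and the conjecture of Baernstein and Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1997 Baernstein and Loss conjectured that the norm of the $k$-plane transform from $L^p(\R^n)$ to $L^q$, $1<q\le n+1$, is attained at a power of $1+|x|^2$. The endpoint $q=n+1$ is a functional form of the Busemann--Straus--Grinberg inequality for sections of bodies. We prove the conjecture for the classical Radon transform, in every dimension and for every admissible exponent: if $s\ge 1$, $p=\frac{n+s}{n-1+s}$ and $q=\frac{n+s}{s}$, then
$$
\|\Rad f\|_q\le \left(\frac{\Gamma(\frac s2)\,\Gamma(\frac{n+s}2)^{n-1}}{\Gamma(\frac{n-1+s}2)^n}\right)^{\frac1{n+s}}\|f\|_p,
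$$
with equality for $f(x)=(1+|x|^2)^{-(n-1+s)/2}$. For planes of arbitrary dimension $k$ we prove the conjecture for all $q\le (n+2)/2$, for all integer $q$, and, for every $q$, in the class of radial functions. The results extend the Busemann--Straus--Grinberg inequality from volume to measures with power densities.
\end{abstract}
\maketitle

\section{Introduction}\label{section:1}

In 1953 Busemann \cite{Bu} determined how large the central hyperplane sections of a convex body of given volume can be on average. His result was extended to subspaces of any dimension by Busemann and Straus \cite{BS} and by Grinberg \cite{Gri}; see \cite{Ga} for the case of Borel sets. If $K$ is a bounded Borel set in $\R^d$ and $B$ is the centered Euclidean ball of the same volume, then for $1\le j\le d-1$
\begin{equation}\label{bsg}
\int |K\cap H|^d\,dH\le \int |B\cap H|^d\,dH ,
\end{equation}
where we integrate over $j$-dimensional subspaces with respect to Haar measure.

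When volume is replaced by a measure, inequalities for sections become statements about the Radon transform. Giannopoulos, Koldobsky and Zvavitch \cite{GKZ} developed this point of view for the slicing and Busemann--Petty problems. One of their proofs rests on \eqref{bsg} and on a functional version of it, due to Dann, Paouris and Pivovarov \cite{DPP}, which involves the $L^1$ and $L^\infty$ norms of the function. Here we study the sharp inequalities in terms of the $L^p$ norms.

Let $1\le k\le n-1$, and let $\nu$ be the Haar probability measure on the Grassmannian $Gr_k$ of $k$-dimensional subspaces of $\R^n$. The \emph{$k$-plane transform} of a function $f$ and its $L^q$ norm are
$$
\Rad_kf(E,y)=\int_{y+E}f,\qquad
\|\Rad_kf\|_q^q=\int_{Gr_k}\int_{E^\bot}|\Rad_kf(E,y)|^q\,dy\,d\nu(E),
$$
where $E\in Gr_k$ and $y\in E^\bot$. The operator $\Rad=\Rad_{n-1}$ is the Radon transform, and $\Rad_1$ is the X-ray transform. By the work of Oberlin and Stein \cite{OS}, Calder\'on \cite{Ca}, Drury \cite{Dru} and Christ \cite{C1}, $\Rad_k$ is bounded from $L^p$ to $L^q$ exactly when $1\le q\le n+1$ and $p=nq/(n-k+kq)$. We leave out the trivial case $q=1$ and write these exponents as
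\begin{equation}\label{exponents}
p=\frac{n+s}{k+s},\qquad q=\frac{n+s}{s},\qquad s\ge 1 .
\end{equation}

Baernstein and Loss \cite{BL} conjectured that the ratio $\|\Rad_kf\|_q/\|f\|_p$ is maximized by
$$
f_s(x)=(1+|x|^2)^{-\frac{k+s}2}.
$$
In other words, they conjectured that for every $f\in L^p(\R^n)$
\begin{equation}\label{main}
\|\Rad_kf\|_q\le A_{n,k,s}\,\|f\|_p,\qquad
A_{n,k,s}=\left(\frac{\Gamma(\frac s2)^{n-k}\,\Gamma(\frac{n+s}2)^{k}}{\Gamma(\frac{k+s}2)^n}\right)^{\frac1{n+s}} .
\end{equation}
They proved \eqref{main} for $q=2$, using Lieb's sharp Hardy--Littlewood--Sobolev inequality \cite{Li}, and for $k=2$ and integer $q$, using symmetrization and an inequality of Bliss \cite{Bl}. The endpoint $q=n+1$ was settled by Christ \cite{C2} for $k=n-1$ and by Drouot \cite{Dro} for all $k$; see also \cite{Fl}. This endpoint is a projective reformulation of \eqref{bsg} with $d=n+1$. To our knowledge no other case was known. For example, for the Radon transform in the plane the best constant was known only for $q=2$ and $q=3$.

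Our first result covers an interval of exponents for planes of every dimension.

\begin{theorem}\label{th:transport}
Let $1\le k\le n-1$ and $1<q\le (n+2)/2$, that is, $s\ge2$. Then \eqref{main} holds for every $f\in L^p(\R^n)$, with equality for $f=f_s$.
\end{theorem}

For the Radon transform we prove the whole conjecture.

\begin{theorem}\label{th:radon}
Let $n\ge 2$ and $k=n-1$. Then for every $1<q\le n+1$ inequality \eqref{main} holds for every $f\in L^p(\R^n)$, with equality for $f=f_s$.
\end{theorem}

The third result solves the radial problem for all parameters. Together with symmetrization, it gives all integer exponents.

\begin{theorem}\label{th:radial}
Let $1\le k\le n-1$ and $1<q\le n+1$. Then \eqref{main} holds for every radial $f\in L^p(\R^n)$. If $q$ is an integer, it holds for every $f\in L^p(\R^n)$.
\end{theorem}

One part of the conjecture is not proved here: non-radial functions when $k\le n-2$ and $q$ is a non-integer between $(n+2)/2$ and $n+1$. By Theorem~\ref{th:radial}, this part would follow from the inequality $\|\Rad_kf\|_q\le\|\Rad_kf^*\|_q$, where $f^*$ is the symmetric decreasing rearrangement of $|f|$. We also do not classify the cases of equality.

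The proofs of Theorems~\ref{th:transport} and \ref{th:radon} do not symmetrize $f$. In Section~\ref{section:2} we transport the measure $f^p\,dx$ by the gradient of a convex function and restrict this one function to all $k$-planes. The resulting Jacobians are averaged over the Grassmannian by the Furstenberg--Tzkoni formula for sections of ellipsoids. The use of the Brenier map for sharp inequalities follows Barthe \cite{Ba} and Cordero-Erausquin, Nazaret and Villani \cite{CNV}. For $k=1$ and $s=2$ the argument is closely related to Serre's inequality for divergence-free tensors \cite{Se}.

In Section~\ref{section:3} we treat the remaining exponents for hyperplanes by passing to the adjoint operator. Busemann's random simplex inequality reduces the problem to maximizing a determinantal energy on the sphere, and we show that the uniform measure is a maximizer. Section~\ref{section:4} uses a symmetry of the radial problem which exchanges $s$ with the codimension $n-k$. In Section~\ref{section:5} we deduce a weighted form of \eqref{bsg}, an inequality comparing sections with projections, and an entropy inequality for marginals.

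We write $|x|$ for the Euclidean norm, $|K|$ for the volume of $K$ in the appropriate dimension, $P_E$ for the orthogonal projection onto $E$, and $\sigma$ for the uniform probability measure on $S^{n-1}$. Since $|\Rad_kf|\le\Rad_k|f|$, it is enough to consider non-negative Borel functions.

\section{Proof of Theorem \ref{th:transport}}\label{section:2}

We first evaluate both sides of \eqref{main} at $f_s$. For $s>0$ put
$$
I_d=\int_{\R^d}(1+|x|^2)^{-\frac{d+s}2}dx=\int_{B_2^d}(1-|z|^2)^{\frac s2-1}dz=\frac{\pi^{d/2}\,\Gamma(\frac s2)}{\Gamma(\frac{d+s}2)} ,
$$
where $B_2^d$ is the open Euclidean unit ball. Then $\|f_s\|_p^p=I_n$ and $\Rad_kf_s(E,y)=I_k(1+|y|^2)^{-s/2}$. Moreover,
$$
\int_{\R^{n-k}}(1+|y|^2)^{-\frac{n+s}2}dy=\frac{I_n}{I_k}.
$$
Hence
\begin{equation}\label{model}
\|\Rad_kf_s\|_q^q=I_k^{n/s}I_n,\qquad
\frac{\|\Rad_kf_s\|_q}{\|f_s\|_p}=\left(\frac{I_k^{\,n}}{I_n^{\,k}}\right)^{\frac1{n+s}}=A_{n,k,s}.
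\end{equation}
Thus $f_s$ gives equality in \eqref{main} for all values of the parameters.

The transport map is supplied by the following theorem; see \cite{Br}, \cite{M1} and \cite[Theorem 4.4]{M2}.

\begin{lemma}[Brenier, McCann]\label{lem:brenier}
Let $F$ and $\beta$ be non-negative integrable Borel functions on $\R^n$ with the same positive integral. There exist an open convex set $U$, a convex function $\phi:U\to\R$ and a Borel set $\Omega\subset U\cap\{F>0\}$ with the following properties. The function $F$ vanishes almost everywhere outside $\Omega$. At every $x\in\Omega$ the function $\phi$ has a second order Taylor expansion, and
$$
F(x)=\beta(\nabla\phi(x))\det D^2\phi(x).
$$
\end{lemma}

In particular, on $\Omega$ we have $\beta(\nabla\phi)>0$ and the matrix $D^2\phi$ is positive definite. For a symmetric matrix $Q$ and a subspace $E$, denote by $\det_EQ$ the determinant of the operator $P_EQ$ acting on $E$.

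\begin{lemma}\label{lem:restriction}
Let $\phi$ and $\Omega$ be as in Lemma~\ref{lem:brenier}. For every $E\in Gr_k$, every $y\in E^\bot$ and every non-negative Borel function $\gamma$ on $E$,
$$
\int_{\Omega\cap(y+E)}\gamma(P_E\nabla\phi(x))\,{\det}_ED^2\phi(x)\,dx\le\int_E\gamma(z)\,dz .
$$
\end{lemma}

\begin{proof}
The restriction $\psi$ of $\phi$ to $U\cap(y+E)$ is convex. At every point of $\Omega\cap(y+E)$ it has a second order expansion, with gradient $P_E\nabla\phi$ and with a positive definite Hessian of determinant $\det_ED^2\phi$. The affine function supporting $\psi$ at such a point touches $\psi$ at no other point. Therefore $\nabla\psi$ is injective on $\Omega\cap(y+E)$.

By Alexandrov's theorem, $\nabla\psi$ is approximately differentiable almost everywhere, with derivative $D^2\psi$. The area formula now shows that the left-hand side is at most the integral of $\gamma$ over the image of $\nabla\psi$.
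\end{proof}

The next identity, proved in \cite{FT}, expresses the fact that centered ellipsoids give equality in \eqref{bsg}.

\begin{lemma}[Furstenberg--Tzkoni]\label{lem:ft}
For every positive definite $n\times n$ matrix $Q$,
$$
\int_{Gr_k}({\det}_EQ)^{-n/2}\,d\nu(E)=(\det Q)^{-k/2}.
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:transport}]
Normalize $f$ so that $\int f^p=I_n$. By \eqref{model}, we have to show that $\|\Rad_kf\|_q^q\le I_k^{n/s}I_n$.

Apply Lemma~\ref{lem:brenier} with $F=f^p$ and $\beta(z)=(1-|z|^2)^{s/2-1}{\bf 1}_{B_2^n}(z)$. Changing $f$ on a null set changes $\Rad_kf$ only on a null set of planes, so we may assume that $f=0$ outside $\Omega$. For $x\in\Omega$ put
$$
Q(x)=D^2\phi(x),\qquad W(x)={\rm Id}-\nabla\phi(x)\otimes\nabla\phi(x).
$$
Both matrices are positive definite, because $|\nabla\phi|<1$ on $\Omega$. We have $\det W=1-|\nabla\phi|^2$ and $\det_EW=1-|P_E\nabla\phi|^2$. The equation in Lemma~\ref{lem:brenier} becomes
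\begin{equation}\label{MA}
f^p=\det Q\cdot(\det W)^{\frac s2-1}\qquad\mbox{on }\Omega .
\end{equation}
For $x\in\Omega$ and $E\in Gr_k$ define
$$
J(x,E)={\det}_EQ(x)\cdot({\det}_EW(x))^{\frac s2-1}.
$$

We estimate $J$ first along a plane and then at a point. Lemma~\ref{lem:restriction}, applied with $\gamma(z)=(1-|z|^2)^{s/2-1}$ on the unit ball of $E$, gives
$$
\int_{\Omega\cap(y+E)}J(x,E)\,dx\le I_k .
$$
Since $q-1=n/s$, H\"older's inequality yields
$$
\big(\Rad_kf(E,y)\big)^q\le I_k^{n/s}\int_{\Omega\cap(y+E)}f(x)^q\,J(x,E)^{-n/s}\,dx .
$$
Integrating over $y\in E^\bot$ and $E\in Gr_k$, we get
\begin{equation}\label{step}
\|\Rad_kf\|_q^q\le I_k^{n/s}\int_\Omega f(x)^q\int_{Gr_k}J(x,E)^{-n/s}\,d\nu(E)\,dx .
\end{equation}

Now fix $x\in\Omega$ and write
$$
J(x,E)^{-n/s}=\Big[({\det}_EQ)^{-n/2}\Big]^{\frac2s}\Big[({\det}_EW)^{-n/2}\Big]^{1-\frac2s}.
$$
Since $s\ge2$, we may apply H\"older's inequality on $Gr_k$. Together with Lemma~\ref{lem:ft} and \eqref{MA}, it gives
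$$
\int_{Gr_k}J(x,E)^{-n/s}\,d\nu(E)\le(\det Q)^{-\frac ks}(\det W)^{-\frac k2(1-\frac2s)}=f(x)^{-pk/s}.
$$
By \eqref{exponents}, $q-pk/s=p$. Hence the right-hand side of \eqref{step} is at most $I_k^{n/s}\int f^p=I_k^{n/s}I_n$.
\end{proof}

\section{Proof of Theorem \ref{th:radon}}\label{section:3}

For $t>0$ and a finite Borel measure $\mu$ on $S^{n-1}$ set
$$
V_{n,t}(\mu)=\int\cdots\int|\det(\xi_1,\ldots,\xi_n)|^t\,d\mu(\xi_1)\cdots d\mu(\xi_n).
$$
Let $M_{n,t}=V_{n,t}(\sigma)$ and $M_{n,0}=1$. The absolute value of the determinant of a standard Gaussian matrix is a product of independent $\chi$ variables with $1,\ldots,n$ degrees of freedom. Dividing out the lengths of the columns, we obtain
\begin{equation}\label{moments}
M_{n,t}=\prod_{j=1}^n\frac{\Gamma(\frac{j+t}2)\,\Gamma(\frac n2)}{\Gamma(\frac j2)\,\Gamma(\frac{n+t}2)} .
\end{equation}

The proof uses one lower bound and one upper bound for such energies. The lower bound is the random simplex inequality of Busemann \cite{Bu} and Groemer \cite{Gro}; for Borel sets see \cite{Pf, Ga}.

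\begin{lemma}[Busemann, Groemer]\label{lem:simplex}
Let $s\ge1$. Among bounded Borel sets $K\subset\R^n$ of given volume, the centered Euclidean ball minimizes
$$
\int_K\cdots\int_K|\det(x_1,\ldots,x_n)|^s\,dx_1\cdots dx_n .
$$
\end{lemma}

Let $h$ be a bounded non-negative Borel function on $S^{n-1}$, and apply the lemma to the star-shaped set with radial function $h^{1/n}$. The ball of the same volume has radius $(\int h\,d\sigma)^{1/n}$. In polar coordinates the inequality reads
\begin{equation}\label{simplex}
M_{n,s}\left(\int_{S^{n-1}}h\,d\sigma\right)^{n+s}\le V_{n,s}\big(h^{\frac{n+s}n}\sigma\big).
\end{equation}

The upper bound is the next lemma. Energies of this type are studied in \cite{BFG}. The case $t=1$ is Urysohn's inequality for zonoids, and the case $t=2$ is the arithmetic-geometric mean inequality for eigenvalues. We need the fractional powers.

\begin{lemma}\label{lem:energy}
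Let $0<t\le2$. For every finite Borel measure $\mu$ on $S^{n-1}$,
$$
V_{n,t}(\mu)\le M_{n,t}\,\mu(S^{n-1})^n .
$$
\end{lemma}

\begin{proof}
We argue by induction on $n$, the case $n=1$ being trivial. Let $n\ge2$. For a probability measure $\mu$ and $\xi\in S^{n-1}$ put
\begin{align*}
U_\mu(\xi)&=\int\cdots\int|\det(\xi,\xi_2,\ldots,\xi_n)|^t\,d\mu(\xi_2)\cdots d\mu(\xi_n),\\
m_\mu(\xi)&=\int|P_{\xi^\bot}\eta|^t\,d\mu(\eta).
\end{align*}
Let $\mu_\xi$ be the image of the measure $|P_{\xi^\bot}\eta|^t\,d\mu(\eta)$ under the map $\eta\mapsto P_{\xi^\bot}\eta/|P_{\xi^\bot}\eta|$. It is a measure of total mass $m_\mu(\xi)$ on the unit sphere of $\xi^\bot$, and $U_\mu(\xi)=V_{n-1,t}(\mu_\xi)$. By the induction hypothesis,
\begin{equation}\label{induction}
U_\mu(\xi)\le M_{n-1,t}\,m_\mu(\xi)^{n-1}.
\end{equation}
For $\mu=\sigma$ this is an equality, and $m_\sigma$ is a constant $m_0$. Thus $M_{n,t}=M_{n-1,t}\,m_0^{n-1}$.

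Next, observe that
$$
|P_{\xi^\bot}\eta|=\tfrac1{\sqrt2}\,\|\xi\otimes\xi-\eta\otimes\eta\|_{HS}.
$$
By Schoenberg's theorem \cite{Sc}, the $t$-th power of a Euclidean distance is conditionally negative definite for $0<t\le2$. Therefore
\begin{equation}\label{schoenberg}
\int m_\mu\,d\mu-m_0=\iint|P_{\xi^\bot}\eta|^t\,d(\mu-\sigma)(\xi)\,d(\mu-\sigma)(\eta)\le0 .
\end{equation}

By weak compactness, $V_{n,t}$ attains its maximum over probability measures at some $\mu$. Differentiating $V_{n,t}((1-\varepsilon)\mu+\varepsilon\delta_\xi)$ at $\varepsilon=0$ shows that $U_\mu(\xi)\le V_{n,t}(\mu)$ for every $\xi$. Since $\int U_\mu\,d\mu=V_{n,t}(\mu)$, equality holds for $\mu$-almost every $\xi$. By \eqref{schoenberg}, the set $\{m_\mu\le m_0\}$ has positive $\mu$-measure. So we can choose $\xi$ with $U_\mu(\xi)=V_{n,t}(\mu)$ and $m_\mu(\xi)\le m_0$. For this $\xi$, inequality \eqref{induction} gives
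$$
V_{n,t}(\mu)\le M_{n-1,t}\,m_0^{n-1}=M_{n,t}.
$$
The general case follows by homogeneity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:radon}]
In view of Theorem~\ref{th:transport}, we may assume that $1\le s\le2$. Parametrize the hyperplanes $\{x:\langle x,\xi\rangle=u\}$ by $(\xi,u)\in S^{n-1}\times\R$, with the measure $d\sigma(\xi)\,du$. This gives the same norm $\|\Rad f\|_q$ as before. The adjoint operator is
$$
\Rad^*g(x)=\int_{S^{n-1}}g(\xi,\langle x,\xi\rangle)\,d\sigma(\xi).
$$
The exponents conjugate to $p$ and $q$ are $n+s$ and $r=(n+s)/n$. By duality, it is enough to prove that
\begin{equation}\label{dual}
\|\Rad^*g\|_{n+s}\le A_{n,n-1,s}\,\|g\|_r
\end{equation}
for every bounded non-negative Borel function $g$ with compact support.

For each $x$, apply \eqref{simplex} to $h(\xi)=g(\xi,\langle x,\xi\rangle)$:
$$
M_{n,s}\,\Rad^*g(x)^{n+s}\le\int\cdots\int|\det(\xi_1,\ldots,\xi_n)|^s\prod_{i=1}^ng(\xi_i,\langle x,\xi_i\rangle)^r\,d\sigma(\xi_1)\cdots d\sigma(\xi_n).
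$$
Put $G(\xi)=\int_\R g(\xi,u)^r\,du$. For linearly independent $\xi_1,\ldots,\xi_n$, the substitution $u_i=\langle x,\xi_i\rangle$ gives
$$
\int_{\R^n}\prod_{i=1}^ng(\xi_i,\langle x,\xi_i\rangle)^r\,dx=\frac{G(\xi_1)\cdots G(\xi_n)}{|\det(\xi_1,\ldots,\xi_n)|}.
$$
Integrating the previous inequality over $x$, we obtain
\begin{align*}
M_{n,s}\|\Rad^*g\|_{n+s}^{n+s}&\le\int\cdots\int|\det(\xi_1,\ldots,\xi_n)|^{s-1}\prod_{i=1}^nG(\xi_i)\,d\sigma(\xi_1)\cdots d\sigma(\xi_n)\\
&\le M_{n,s-1}\left(\int G\,d\sigma\right)^n=M_{n,s-1}\|g\|_r^{n+s}.
\end{align*}
The second inequality is Lemma~\ref{lem:energy} with $t=s-1$ if $s>1$, and it is an identity if $s=1$. Finally, by \eqref{moments},
$$
\frac{M_{n,s-1}}{M_{n,s}}=\frac{\Gamma(\frac s2)}{\Gamma(\frac{n+s}2)}\cdot\frac{\Gamma(\frac{n+s}2)^n}{\Gamma(\frac{n-1+s}2)^n}=A_{n,n-1,s}^{\,n+s}.
$$
This proves \eqref{dual}.
\end{proof}

\section{Proof of Theorem \ref{th:radial}}\label{section:4}

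On radial functions the $k$-plane transform is a fractional integral. We study it with real parameters. Let $a,b,c>0$, and put
$$
N=a+b+c,\qquad p=\frac N{b+c},\qquad q=\frac Nc .
$$
For a non-negative function $F$ on $(0,\infty)$ define
$$
TF(u)=\int_u^\infty F(t)(t-u)^{b-1}dt,\qquad
\Lambda(F)=\frac{\left(\int_0^\infty (TF)^q\,u^{a-1}du\right)^{1/q}}{\left(\int_0^\infty F^p\,t^{a+b-1}dt\right)^{1/p}} .
$$
For $b=1$ the following lemma is the inequality of Bliss \cite{Bl}.

\begin{lemma}\label{lem:bliss}
If $\max(a,c)\ge1$, then $\Lambda$ attains its maximum at $F_0(t)=(1+t)^{-b-c}$.
\end{lemma}

\begin{proof}
Denote by ${\rm B}$ the beta function. We have $TF_0(u)={\rm B}(b,c)(1+u)^{-c}$. Since ${\rm B}(b,c){\rm B}(a,b+c)={\rm B}(a,b){\rm B}(a+b,c)$, it follows that
\begin{equation}\label{beta-model}
\begin{split}
\int_0^\infty F_0^p\,t^{a+b-1}dt&={\rm B}(a+b,c),\\
\int_0^\infty(TF_0)^q\,u^{a-1}du&={\rm B}(b,c)^{q-1}{\rm B}(a,b){\rm B}(a+b,c).
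\end{split}
\end{equation}

\emph{The case $c\ge1$.} We follow the proof of Theorem~\ref{th:transport}. By approximation and Fatou's lemma we may assume that $F$ is continuous and strictly positive. Normalize it so that $\int F^pt^{a+b-1}dt={\rm B}(a+b,c)$. Then there is an increasing $C^1$ bijection $\theta:(0,\infty)\to(0,1)$ such that
\begin{equation}\label{MA1}
F^p\,t^{a+b-1}=\theta^{a+b-1}(1-\theta)^{c-1}\theta' .
\end{equation}

Fix $u>0$. For $t>u$ write $v=u/t$ and $\tau=\theta(t)(1-v)$. As $t$ runs over $(u,\infty)$, $\tau$ increases from $0$ to $1$, and
$$
\partial_t\tau=\frac\theta t\,v+\theta'\,(1-v),\qquad 1-\tau=v+(1-\theta)(1-v).
$$
Put $J(t,u)=(\theta/t)^{b-1}(1-\tau)^{c-1}\partial_t\tau$. Then
$$
\int_u^\infty J(t,u)(t-u)^{b-1}dt=\int_0^1\tau^{b-1}(1-\tau)^{c-1}d\tau={\rm B}(b,c).
$$
By H\"older's inequality,
$$
TF(u)^q\le{\rm B}(b,c)^{q-1}\int_u^\infty F^qJ^{1-q}(t-u)^{b-1}dt .
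$$
Integrate this against $u^{a-1}du$ and substitute $u=tv$. With $d\rho(v)=v^{a-1}(1-v)^{b-1}dv$, we get
\begin{equation}\label{step1}
\int_0^\infty(TF)^qu^{a-1}du\le{\rm B}(b,c)^{q-1}\int_0^\infty F^q\,t^{a+b-1}\int_0^1J(t,tv)^{1-q}\,d\rho(v)\,dt .
\end{equation}

The role of Lemma~\ref{lem:ft} is now played by the classical identity
$$
\int_0^1\big(\lambda v+\lambda'(1-v)\big)^{-a-b}\,d\rho(v)={\rm B}(a,b)\,\lambda^{-a}(\lambda')^{-b},\qquad\lambda,\lambda'>0 .
$$
Since $q-1=(a+b)/c$, we have
$$
J^{1-q}=\Big(\frac\theta t\Big)^{-\frac{(b-1)(a+b)}c}\Big[(\partial_t\tau)^{-a-b}\Big]^{\frac1c}\Big[(1-\tau)^{-a-b}\Big]^{1-\frac1c}.
$$
Apply H\"older's inequality, which is allowed because $c\ge1$, and use the identity above for both brackets. Since $(b-1)(a+b)+a=b(a+b-1)$, we obtain from \eqref{MA1}
$$
\int_0^1J^{1-q}\,d\rho\le{\rm B}(a,b)\left[\Big(\frac\theta t\Big)^{a+b-1}\theta'\,(1-\theta)^{c-1}\right]^{-b/c}={\rm B}(a,b)\,F^{-pb/c}.
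$$
As $q-pb/c=p$, the right-hand side of \eqref{step1} is at most ${\rm B}(b,c)^{q-1}{\rm B}(a,b){\rm B}(a+b,c)$. By \eqref{beta-model}, $\Lambda(F)\le\Lambda(F_0)$.

\emph{The case $a\ge1$.} Write $F(t)=t^{-b-c}\Phi(1/t)$. The substitution $x=1/t$ gives
\begin{align*}
\int_0^\infty F^pt^{a+b-1}dt&=\int_0^\infty\Phi^px^{c-1}dx,\\
TF(u)&=\int_0^{1/u}\Phi(x)(1-xu)^{b-1}x^{c-1}dx .
\end{align*}
The exponent conjugate to $q$ is $N/(a+b)$. By duality, $\sup\Lambda$ is therefore the supremum, over non-negative $\Phi$ and $\Psi$, of the ratio
\begin{equation}\label{bilinear}
\frac{\displaystyle\iint_{xu<1}\Phi(x)\Psi(u)\,(1-xu)^{b-1}\,x^{c-1}u^{a-1}\,dx\,du}
{\displaystyle\Big(\int_0^\infty\Phi^{\frac N{b+c}}x^{c-1}dx\Big)^{\frac{b+c}N}\Big(\int_0^\infty\Psi^{\frac N{a+b}}u^{a-1}du\Big)^{\frac{a+b}N}} .
\end{equation}
Put $\Phi_0(x)=(1+x)^{-b-c}$ and $\Psi_0(u)=(1+u)^{-a-b}$. The function $\Phi_0$ corresponds to $F_0$, and $\Psi_0$ is proportional to $(TF_0)^{q-1}$. So the value of \eqref{bilinear} at $(\Phi_0,\Psi_0)$ is $\Lambda(F_0)$. By the first case, this pair maximizes \eqref{bilinear} whenever $c\ge1$.

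Both the ratio \eqref{bilinear} and the pair $(\Phi_0,\Psi_0)$ are invariant under the exchange $(c,x,\Phi)\leftrightarrow(a,u,\Psi)$. Hence the pair is also a maximizer whenever $a\ge1$, and again $\sup\Lambda=\Lambda(F_0)$.
\end{proof}

For integer exponents we use a known rearrangement inequality, which goes back to Christ \cite{C1}; see also \cite{BL}. We include its proof.

\begin{lemma}[Christ]\label{lem:rearr}
Let $q\in\{2,\ldots,n+1\}$, let $p$ be given by \eqref{exponents}, and let $f\in L^p(\R^n)$ be non-negative. Then $\|\Rad_kf\|_q\le\|\Rad_kf^*\|_q$.
\end{lemma}

\begin{proof}
Fix a unit vector $e$. Almost every $k$-plane has the form
$$
\{x+(\langle w,x\rangle+h)e:\ x\in\pi\},
$$
where $\pi$ is a $k$-plane in $e^\bot$, the vector $w$ is parallel to $\pi$, and $h\in\R$. In these coordinates the invariant measure on $k$-planes is a constant multiple of $(1+|w|^2)^{-(n+1)/2}\,dw\,dh\,d\pi$, and the area element on the plane is $(1+|w|^2)^{1/2}dx$. Thus $\|\Rad_kf\|_q^q$ is a constant multiple of the integral, over $\pi$ and over $x_1,\ldots,x_q\in\pi$, of
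$$
\iint(1+|w|^2)^{-\frac{n+1-q}2}\prod_{i=1}^qf\big(x_i+(\langle w,x_i\rangle+h)e\big)\,dw\,dh .
$$
Since $q\le n+1$, the weight is a mixture of indicator functions of origin-symmetric convex sets in the variables $(w,h)$. By the Brascamp--Lieb--Luttinger inequality \cite{BLL}, the last integral does not decrease when $f$ is replaced by its Steiner symmetral in the direction $e$.

Some sequence of successive Steiner symmetrals of $f$ converges to $f^*$ in $L^p$ (see \cite{VS}), and $\Rad_k:L^p\to L^q$ is bounded \cite{C1}. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:radial}]
The case $k=n-1$ is contained in Theorem~\ref{th:radon}, so let $n-k\ge2$. Put
$$
a=\frac{n-k}2,\qquad b=\frac k2,\qquad c=\frac s2 .
$$
Then the exponents $p$ and $q$ of this section agree with \eqref{exponents}. If $f(x)=F(|x|^2)$, polar coordinates show that $\Rad_kf(E,y)$ is a constant multiple of $TF(|y|^2)$, and that $\|\Rad_kf\|_q/\|f\|_p$ is a constant multiple of $\Lambda(F)$. Since $a\ge1$, Lemma~\ref{lem:bliss} shows that this ratio is largest for $F=F_0$, that is, for $f=f_s$. By \eqref{model}, inequality \eqref{main} holds for radial functions.

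The statement for integer $q$ now follows from Lemma~\ref{lem:rearr}, because $\|f^*\|_p=\|f\|_p$.
\end{proof}

\section{Applications}\label{section:5}

In this section we say that $(n,k,s)$ is \emph{covered} if $s\ge1$ and at least one of the following holds: $k=n-1$, or $s\ge2$, or $n/s$ is an integer. For such triples, \eqref{main} holds for all $f\in L^p(\R^n)$.

\subsection{A Busemann--Straus--Grinberg inequality for measures}
For a Borel subset $S$ of $\R^{n+1}$, or of one of its subspaces, put $\mu_s(S)=\int_S|x_{n+1}|^{s-1}dx$. The integral is taken with respect to Lebesgue measure of the corresponding dimension.

\begin{co}\label{co:weighted}
Let $(n,k,s)$ be covered, and let $q=(n+s)/s$. Among origin-symmetric star bodies $K$ in $\R^{n+1}$ with a given value of $\mu_s(K)$, the centered Euclidean ball maximizes
$$
\int\mu_s(K\cap H)^q\,|P_He_{n+1}|^{q-n-1}\,dH ,
$$
where the integral is over $(k+1)$-dimensional subspaces of $\R^{n+1}$.
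\end{co}

For $s=1$ this is \eqref{bsg}.

\begin{proof}
Let $\|\cdot\|_K$ be the Minkowski functional of $K$, and put $f(x)=\|(x,1)\|_K^{-k-s}$ for $x\in\R^n$. Almost every $H$ is the linear span of $(y+E)\times\{1\}$ for some $E\in Gr_k$ and $y\in E^\bot$. Put $\lambda=(1+|y|^2)^{1/2}$. Then $|P_He_{n+1}|=1/\lambda$, and $dH$ is a constant multiple of $\lambda^{-n-1}dy\,d\nu(E)$. Integrating along the rays $t(x,1)$, we get
$$
\mu_s(K)=\frac2{n+s}\,\|f\|_p^p,\qquad \mu_s(K\cap H)=\frac{2\lambda}{k+s}\,\Rad_kf(E,y).
$$
The powers of $\lambda$ cancel, so the integral in the statement is a constant multiple of $\|\Rad_kf\|_q^q$. Centered balls correspond to multiples of $f_s$, and the result follows from \eqref{main}.
\end{proof}

\subsection{Sections and projections}
When $s=2$, the ball in the proof of Theorem~\ref{th:transport} may be replaced by any convex body. This gives a quotient inequality for the Radon transform.

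\begin{co}\label{co:projections}
Let $L$ be a convex body in $\R^n$, let $1\le k\le n-1$, and put $p=\frac{n+2}{k+2}$ and $q=\frac{n+2}2$. For every $f\in L^p(\R^n)$,
$$
\int_{Gr_k}\int_{E^\bot}\frac{|\Rad_kf(E,y)|^q}{|P_EL|^{n/2}}\,dy\,d\nu(E)\le\frac{\|f\|_p^q}{|L|^{k/2}} .
$$
In particular, for every Borel set $K$ of finite positive volume,
$$
\left(\frac1{|K|}\int_K\int_{Gr_k}\left(\frac{|K\cap(x+E)|}{|P_EL|}\right)^{n/2}d\nu(E)\,dx\right)^{2/n}\le\left(\frac{|K|}{|L|}\right)^{k/n}.
$$
\end{co}

\begin{proof}
Let $f\ge0$ and $\int f^p=|L|$. Apply Lemma~\ref{lem:brenier} with $F=f^p$ and $\beta={\bf 1}_L$, and assume as before that $f=0$ outside $\Omega$. Lemma~\ref{lem:restriction} with $\gamma={\bf 1}_{P_EL}$ and H\"older's inequality give
$$
\big(\Rad_kf(E,y)\big)^q\le|P_EL|^{n/2}\int_{\Omega\cap(y+E)}f^q\,({\det}_ED^2\phi)^{-n/2}.
$$
Divide by $|P_EL|^{n/2}$, integrate, and use Lemma~\ref{lem:ft}. The left-hand side of the first inequality is then at most
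$$
\int_\Omega f^{q-pk/2}=\int f^p=|L|=\frac{\|f\|_p^q}{|L|^{k/2}}.
$$
The second inequality is the case $f={\bf 1}_K$.
\end{proof}

\subsection{R\'enyi entropies of marginals}
The R\'enyi entropy of order $r>1$ of a random vector $X$ with density $f$ is $h_r(X)=\frac1{1-r}\log\int f^r$. The density of $P_{E^\bot}X$ is $\Rad_kf(E,\cdot)$. Hence, for covered $(n,k,s)$ and $f\in L^p(\R^n)$, inequality \eqref{main} takes the form
$$
\int_{Gr_k}\exp\Big(-\frac ns\,h_q(P_{E^\bot}X)\Big)\,d\nu(E)\le A_{n,k,s}^{\,q}\,\exp\Big(-\frac{n-k}s\,h_p(X)\Big).
$$
Equality holds for the multivariate Student distribution with density proportional to $f_s$, provided that $s>n-k$, so that $f_s$ is integrable. By Markov's inequality, for every $t>0$,
$$
h_q(P_{E^\bot}X)\ge\frac{n-k}n\,h_p(X)-\frac{n+s}n\log A_{n,k,s}-\frac{st}n
$$
for all $E$ outside a set of measure at most $e^{-t}$. This complements the bounds of \cite{DPP} for marginals of bounded densities.

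\subsection{The Hardy--Littlewood--Sobolev inequality}
The exponent $q=2$ corresponds to $s=n\ge2$, so it lies in the range of Theorem~\ref{th:transport}. For non-negative $f$ one has
$$
\|\Rad_kf\|_2^2=c_{n,k}\iint\frac{f(x)f(x')}{|x-x'|^{n-k}}\,dx\,dx',
$$
where $c_{n,k}$ depends only on $n$ and $k$. This is the identity through which Baernstein and Loss deduced the case $q=2$ from \cite{Li}. Read in the opposite direction, it shows that Section~\ref{section:2} gives a proof by mass transport of Lieb's sharp inequality for the kernels $|x-x'|^{-j}$, $j=1,\ldots,n-1$.

\end{document}
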